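\documentclass[11pt,oneside]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[headings]{fullpage}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\MM}{\mathbb M}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\vac}{\mathbf 1}
\newcommand{\vn}{V^{\natural}}
\newcommand{\Ru}{\mathit{Ru}}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\aru}{A_{\Ru}}
\newcommand{\cgRu}{\Omega_{\Ru}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{{\bar 0}}
\newcommand{\od}{{\bar 1}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{sthm}{Theorem}
\numberwithin{equation}{subsection}
\title{\textsc{Self-dual vertex operator algebras for Rudvalis's group\\ and for every finite group}}
\author{Claude}
\date{Autonomous unpublished manuscript}

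\begin{document}
\maketitle

\begin{abstract}
We show that every finite group is the full automorphism group of a strongly rational self-dual vertex operator algebra. In particular the Rudvalis group, which Duncan realized up to a factor of order seven using a superalgebra with enhanced conformal structure, is realized exactly and with no extra structure. We also prove Duncan's conjecture that his superalgebra is characterized by its rank, self-duality, a vanishing condition, and its local algebra regarded as an extension of the Virasoro algebra.
\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns the question of which finite groups are full symmetry groups of vertex operator algebras (VOAs).

The model is the Moonshine VOA $\vn$ of \cite{FLM}. It is self-dual, meaning that it is its own only irreducible module, and its automorphism group is the Monster $\MM$. Frenkel, Lepowsky and Meurman hoped for similar descriptions of the other finite simple groups (see \cite{Lep}). H\"ohn \cite{Hoe} obtained the Baby Monster, up to a factor of two, from a vertex operator superalgebra (VOSA), and Griess \cite{Gri} obtained $O^+_{10}(2)$ from a VOA that is not self-dual. Any finite group acts on some self-dual VOA, by permuting tensor factors, and such actions are studied in \cite{EG}. The difficulty is to exclude further symmetries.

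Duncan excludes them by adding structure. An \emph{enhanced} VOSA $(U,\Omega)$ carries a distinguished vertex Lie subalgebra $[\Omega]$, generated by a set $\Omega$ of vectors that automorphisms must fix. The Lie superalgebra $\mc A(\Omega)$ of formal modes of $[\Omega]$ is its \emph{local algebra}. Conway's group is realized this way in \cite{DunCo}. The main theorem of \cite{Dun} gives a self-dual enhanced VOSA $(\aru,\cgRu)$ of rank $28$ with automorphism group $7\times\Ru$, where $\Ru$ is the Rudvalis group. The sequel \cite{DunII} realizes a four-fold cover of $\Ru$ in rank $-28$. In both cases the group becomes infinite when the enhancement is forgotten.

Our first result removes the enhancement, the odd part and the cyclic factor, and it applies to all finite groups.

\begin{sthm}[\ref{thm:all}]
For every finite group $G$ there are strongly rational self-dual VOAs $V$, of arbitrarily large rank, with $V_1=0$ and $\Aut(V)\cong G$.
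\end{sthm}

We know of no earlier self-dual VOA whose full automorphism group is $\Ru$. The ranks we obtain are very large, however, and the construction does not single out one VOA. What distinguishes Duncan's object is the characterization conjectured in \cite[\S5.4]{Dun}. Our second result establishes it.

\begin{sthm}[\ref{thm:unique}]
Let $(U,\Omega)$ be a strongly rational self-dual enhanced VOSA of rank $28$ with no non-zero odd vectors of degree less than $7/2$. Suppose there is an isomorphism $\mc A(\cgRu)\to\mc A(\Omega)$ that matches the Virasoro modes $L(n)$. Then $(U,\Omega)$ is isomorphic to $(\aru,\cgRu)$.
\end{sthm}

This statement fixes two points of interpretation. We read ``nice rational'' in \cite{Dun} as strongly rational, so that $C_2$-cofiniteness is included. We also require the isomorphism of local algebras to respect their Virasoro subalgebras, and make no claim about graded isomorphisms that do not. No unitarity is assumed for $U$ or $\Omega$.

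Both proofs use the theorem, from a recent preprint of Riesen \cite{Rie}, that strong rationality passes to fixed points of finite groups. The first combines it with Frucht's theorem on graphs \cite{Fru}. Entin and Tsang \cite{ET} have shown that every finite group is a normalizer quotient in a symmetric group, and we need a variant of this with cohomological conditions. The second proof follows the plan of \cite{DunCo} in first identifying the underlying VOSA and then the orbit of the extra generator. Most of the work is in the latter step.

\subsection{Outline}

In \S\ref{sec:orb} we recall orbifold theory and draw two consequences. In \S\ref{sec:all} we attach a self-dual VOA to a graph and compute its symmetries. In \S\ref{sec:Ru} we show that $\cgRu$ generates the whole fixed-point subalgebra of $7\times\Ru$, and in \S\ref{sec:uniq} we deduce the characterization. Sections \ref{sec:Ru} and \ref{sec:uniq} are independent of \S\ref{sec:all}.

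\subsection{Notation}

We work over $\CC$. Rank means central charge, and degree means $L(0)$-eigenvalue. In a VOSA the even vectors have integer degree and the odd vectors have degree in $\ZZ+\frac12$. A VOA is \emph{strongly rational} if it is simple, self-contragredient, rational, $C_2$-cofinite and of CFT type. We use the same term for a simple VOSA whose even part has these properties.

We write $Y(a,z)=\sum a_{(n)}z^{-n-1}$, and $a(m)=a_{(m+d-1)}$ when $a$ has degree $d$. We set $T=L(-1)$ and $\ch M=\sum\dim(M_d)q^d$. Angle brackets denote generated vertex subalgebras. Ideals are graded and $T$-stable. As in \cite{Dun}, an isomorphism $(U,\Omega)\to(U',\Omega')$ is an isomorphism of VOSAs carrying $[\Omega]$ onto $[\Omega']$.

\section{Orbifolds}\label{sec:orb}

We state the results we need in \S\ref{sec:orb:fix}, and apply them to automorphisms in \S\ref{sec:orb:aut}.

\subsection{Fixed points}\label{sec:orb:fix}

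Let $W$ be a strongly rational VOA and $K$ a finite group of automorphisms. If $W$ is self-dual, it has a unique irreducible $g$-twisted module $W(g)$ for each $g\in K$ \cite{DLM}. We write $\rho(g)$ for its lowest degree.

\begin{thm}\label{thm:orb}
\begin{enumerate}
\item[(a)] $W^K$ is strongly rational \cite[Theorem 1.4]{Rie} (which builds on \cite{Miy,CM,McR}), so its weak modules are completely reducible \cite{ABD}. Each irreducible $W^K$-module occurs in an irreducible $g$-twisted $W$-module, for $g$ in a unique conjugacy class of $K$ \cite{DRX}, \cite[Theorem 1.5]{Rie}.
\end{enumerate}
Suppose also that $W$ is self-dual and $\rho(g)>0$ for $g\neq1$.
\begin{enumerate}
\item[(b)] The modular category of $W^K$-modules is the Drinfeld center of $\mathrm{Vec}_K^\alpha$ for a class $\alpha=\alpha(W,K)\in H^3(K,\CC^\times)$. The modules occurring in $W$ generate the standard subcategory $\mc E_K\simeq\mathrm{Rep}(K)$, in which $W$ is the algebra of functions on $K$ \cite{Kir,DNR}. The class $\alpha$ is additive under tensor products of VOAs \cite[\S7]{DNR} and compatible with restriction to subgroups \cite{DS}.
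\item[(c)] Simple extensions of $W^K$ of CFT type, and their isomorphisms, correspond to connected commutative separable algebras with trivial twist in this category, and their isomorphisms. These extensions are strongly rational, and they are self-dual exactly when the algebra has dimension $|K|$ \cite{HKL,KO}.
\end{enumerate}
\end{thm}

\subsection{Automorphisms}\label{sec:orb:aut}

In this subsection we assume that $W$ is self-dual and generated by $W_2$, and that $\rho(g)>2$ for all $g\ne1$ in $K$.

\begin{lem}\label{lem:lift}
Every automorphism of $W^K$ preserves $\mc E_K$, and $\Aut(W^K)\cong N_{\Aut(W)}(K)/K$.
\end{lem}
\begin{proof}
The irreducible $W^K$-modules with lowest degree at most $2$ all lie in $\mc E_K$. They generate it, since $K$ acts faithfully on $W_2$. So any $\sigma\in\Aut(W^K)$ preserves $\mc E_K$.

Twisting the extension $W^K\subset W$ by $\sigma$ therefore gives a connected commutative separable algebra of dimension $|K|$ in $\mathrm{Rep}(K)$. This is the algebra of functions on a transitive $K$-set with $|K|$ points, so it is isomorphic to $W$. Thus $\sigma$ extends to $W$. The automorphisms of $W$ that are trivial on $W^K$ are those of this function algebra, and they form $K$. So any extension of $\sigma$ normalizes $K$.
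\end{proof}

\begin{lem}\label{lem:gauge}
Suppose that $K$ is perfect, $H^2(K,\CC^\times)=0$ and $\alpha(W,K)=0$. Then $W^K$ has a strongly rational self-dual extension $V$ such that $V/W^K$ has no constituent in $\mc E_K$. Every automorphism of $W^K$ extends uniquely to $V$.
\end{lem}
\begin{proof}
The center of $\mathrm{Vec}_K$ consists of $K$-graded vector spaces with a compatible $K$-action, and $\mc E_K$ consists of those supported at the identity. Let $V$ correspond to the group algebra $\CC K$ with the conjugation action.

By \cite[Theorem 3.5.1]{Dav}, every connected commutative separable algebra of dimension $|K|$ is induced from a twisted group algebra of a subgroup $K'$. Its identity component is the algebra of functions on $K/K'$. The condition on $V/W^K$ forces $K'=K$, and the twisting is then trivial as $H^2(K,\CC^\times)=0$. So $V$ is the only such extension. Automorphisms of $W^K$ preserve $\mc E_K$, and hence extend to $V$. Two extensions differ by an automorphism of the graded algebra $\CC K$. This is a linear character of $K$, and so is trivial.
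\end{proof}

\section{Finite groups}\label{sec:all}

We encode a graph in a permutation group in \S\ref{sec:all:graph}, construct a VOA from it in \S\ref{sec:all:cnst}, and determine its symmetries in \S\ref{sec:all:sym}.

\subsection{Graphs}\label{sec:all:graph}

The Mathieu group $M_{23}$ is simple, has no outer automorphisms, and is doubly transitive on a set $\Sigma$ of $23$ points \cite{ATLAS}. It satisfies $H_i(M_{23},\ZZ)=0$ for $i=1,2,3$ \cite{Mil}.

Let $\mc G$ be a finite simple graph without isolated vertices. Take a copy $S_e$ of $M_{23}$ for each edge $e$, and set $P=\prod_eS_e$. For each vertex $v$, the group $P$ acts on $\Sigma_v=\prod_{e\ni v}\Sigma$ through its quotient $P_v=\prod_{e\ni v}S_e$. Let $I$ be the disjoint union of the $\Sigma_v$, and set $n=|I|$.

\begin{lem}\label{lem:norm}
We have $N_{\Sym(I)}(P)/P\cong\Aut(\mc G)$.
\end{lem}
\begin{proof}
The normalizer permutes the orbits $\Sigma_v$ and the simple factors $S_e$. It preserves incidence, since $S_e$ acts non-trivially on $\Sigma_v$ exactly when $v\in e$. The resulting map to $\Aut(\mc G)$ is surjective, because graph automorphisms act naturally on $I$.

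An element of the kernel induces an inner automorphism on each $S_e$. Modulo $P$ we may therefore assume that it centralizes $P$. It is then trivial, since it preserves each $\Sigma_v$, and the stabilizer in $P$ of a point of $\Sigma_v$ fixes no other point of $\Sigma_v$.
\end{proof}

\begin{lem}\label{lem:graph}
Given a finite group $G$, we can choose $\mc G$ so that $\Aut(\mc G)\cong G$ and $n$ is an arbitrarily large multiple of $|\MM|$.
\end{lem}
\begin{proof}
By \cite{Fru} there is a connected graph with at least one edge and automorphism group $G$. Add as a second component the tree formed by joining paths of lengths $1$, $2$ and $l$ at one end. For large $l$ this does not change the group. Increasing $l$ by one adds $23^2$ to $n$. Since $23$ always divides $n$, and divides $|\MM|$ exactly once, infinitely many $l$ are suitable.
\end{proof}

\subsection{Construction}\label{sec:all:cnst}

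Fix such a graph. Set $W_v=(\vn)^{\otimes\Sigma_v}$, with Virasoro element $\omega_v$, and set $W=\bigotimes_vW_v$. (Letters $v,w$ as subscripts denote vertices.) Then $W$ is generated by its degree two subspace. This is a direct sum of $n$ copies of the Griess algebra, which is unital and indecomposable. Hence $\Aut(W)=\MM\wr\Sym(I)$.

Letting $\MM$ act diagonally, we obtain an action of $K_v=\MM\times P_v$ on $W_v$, and groups
\[
K=\MM\times P\;\le\;\widetilde K=\prod_vK_v\;\le\;\Aut(W).
\]

\begin{lem}\label{lem:weights}
If $1\ne g\in K_v$ then $W_v(g)$ has lowest degree greater than $2$. Hence \S\ref{sec:orb:aut} applies to both $K$ and $\widetilde K$.
\end{lem}
\begin{proof}
Write $g=(m,p)$, and let $T_m$ be the McKay--Thompson series of $m$. The graded trace of $g$ is $\prod T_{m^l}(l\tau)$, the product being over the cycles of $p$, with $l$ the cycle length. By \cite{DLM}, applying $\tau\mapsto-1/\tau$ gives a non-zero multiple of the character of the twisted module. So the lowest degree is
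\[
\sum_{\text{cycles}}\Big(l-\frac1l+\frac{\rho(m^l)}{l}\Big),
\]
where $\rho$ refers to $\vn$. For $m\neq1$, Monstrous Moonshine \cite{Bor} shows that $T_m(-1/\tau)$ is either bounded at the cusp or equal to $T_m(\tau/N)$ for some $N\ge2$. Thus $\rho(m)\geq1/2$. If $p=1$ the sum is at least $23/2$. Otherwise $p$ is a non-trivial even permutation, and the sum is at least $8/3$.
\end{proof}

The group $K$ is perfect and has trivial Schur multiplier, since this is true of its simple factors. By the K\"unneth formula, restriction $H^3(K,\CC^\times)\to H^3(\MM,\CC^\times)$ is an isomorphism. It sends $\alpha(W,K)$ to $n\,\alpha(\vn,\MM)$, which vanishes because $|\MM|$ divides $n$. So Lemma \ref{lem:gauge} yields a self-dual extension $V$ of $W^K$, of rank $24n$.

\subsection{Symmetries}\label{sec:all:sym}

It remains to recognize $W^K$ inside $V$.

\begin{prop}\label{prop:preserve}
We have $V_1=0$, and every automorphism $\sigma$ of $V$ preserves $W^K$.
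\end{prop}
\begin{proof}
The constituents of $V/W^K$ occur in the modules $W(g)$ with $g\neq1$. So $V$ and $W^K$ agree in degrees up to $2$. The Monster fixes only multiples of the Virasoro element in $\vn_2$. Hence $V_1=0$ and $V_2=\bigoplus_v\CC\omega_v$. The $\omega_v/2$ are the primitive idempotents of $V_2$ for the product $a_{(1)}b$. Therefore $\sigma$ permutes them, and permutes the spaces
\[
X_v=\{a\in V\mid \omega_w(0)a=0\text{ for all }w\ne v\}.
\]

A non-trivial $g\in K$ acts non-trivially on at least two of the $W_w$, because every edge has two ends. By Lemma \ref{lem:weights}, $W(g)=\bigotimes_wW_w(g)$ then contributes nothing to $X_v$. So $X_v=W_v^{K_v}$, and $\sigma$ preserves the subalgebra $W^{\widetilde K}$ that the $X_v$ generate.

By Theorem \ref{thm:orb}(a), $W^K$ is the sum of those irreducible $W^{\widetilde K}$-submodules of $V$ that lie in $\mc E_{\widetilde K}$. This category is preserved by $\sigma$, by Lemma \ref{lem:lift}.
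\end{proof}

\begin{thm}\label{thm:all}
For every finite group $G$ there are strongly rational self-dual VOAs $V$, of arbitrarily large rank, with $V_1=0$ and $\Aut(V)\cong G$.
\end{thm}
\begin{proof}
Proposition \ref{prop:preserve} and Lemmas \ref{lem:lift} and \ref{lem:gauge} give $\Aut(V)\cong N_{\Aut(W)}(K)/K$. The normalizer of $K$ normalizes $K\cap\MM^I$, which is the diagonal copy of $\MM$. Since $\MM$ has trivial center, the normalizer of that copy is $\MM\times\Sym(I)$. Hence $\Aut(V)\cong N_{\Sym(I)}(P)/P\cong G$, by Lemmas \ref{lem:norm} and \ref{lem:graph}.
\end{proof}

\section{The Rudvalis group}\label{sec:Ru}

We now turn to Duncan's VOSA, which we abbreviate to $A$. We describe it in \S\ref{sec:Ru:lat}, study a vector of degree four in \S\ref{sec:Ru:four}, and determine $\langle\cgRu\rangle$ in \S\ref{sec:Ru:gen}.

\subsection{Lattice description}\label{sec:Ru:lat}

Let $F$ be the VOSA of $56$ free fermions. Then $A_\ev=F_\ev$, and $A_\od$ is half of the canonically twisted $F$-module. Equivalently, $A$ is the lattice VOSA of
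\[
D_{28}^+=D_{28}\cup(h+D_{28}),\qquad h=(\tfrac12,\dots,\tfrac12).
\]
The set $\cgRu$ consists of $\omega$, a basis of $\CC e^h+\CC e^{-h}$, and a vector $\varrho$.

Let $C=\langle e^{h},e^{-h}\rangle$, and let $B$ be the commutant of $h$, with Virasoro element $\omega_B$. So $B$ is the lattice VOSA of $D_{28}^+\cap h^\perp$. Its even part is $V_{A_{27}}$, and $B_1=\mathfrak{sl}_{28}$. It is generated by $E=B_{7/2}=\bigwedge^{14}\CC^{28}$, which contains $\varrho$. The formula $e_{(6)}e'=b(e,e')\vac$ defines a non-degenerate symmetric form $b$ on $E$.

We use the following facts from \cite[\S\S5--6]{Dun} (see also \cite{ATLAS}).
\begin{enumerate}
\item[(R1)] The stabilizer of $\varrho$ in $\SL_{28}$ is $\widehat H=14\circ2.\Ru$, which lies in $SU(28)$. Its image in $\Aut(A)$ is $H=7\times\Ru$. We have $E^{\Ru}=\CC\varrho$.
\item[(R2)] The modules $\mathfrak{sl}_{28}$, $\bigwedge^2\CC^{28}$ and $\bigwedge^4\CC^{28}$ are irreducible for $2.\Ru$.
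\item[(R3)] Non-central elements of $2.\Ru$ have trace of absolute value at most $4$ on $\CC^{28}$.
\end{enumerate}
The factor of order seven fixes $e^\lambda$ exactly when $7$ divides $(h,\lambda)$. Hence $A^H=C\otimes B^{\Ru}$.

The VOSA $A$ is unitary \cite{AL}. Its antilinear involution $\Theta$ preserves $B$ and commutes with $SU(28)$. If a subalgebra of $B$ contains $\omega_B$ and is $\Theta$-stable, then its orthogonal complement is a submodule for it. The form $b$ is real on the real points of $E$, and is definite there since $SU(28)$ acts irreducibly. We scale $\varrho$ to be real, so that $b(\varrho,\varrho)\ne0$.

Let $\theta$ be a unitary automorphism of $A$ lifting $-1$ on the lattice, and set $\Gamma=\Aut(B)$.

\begin{lem}\label{lem:stab}
The group $\Gamma$ is generated by the images of $\SL_{28}$ and $\theta$. The stabilizer of $\varrho$ in $\Gamma$ is $\Ru$.
\end{lem}
\begin{proof}
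These elements induce all automorphisms of $B_1$. An automorphism that is trivial on $B_1$ is $\pm1$ on $E$, and $-1$ is realized by $\sqrt{-1}\cdot\mathrm{Id}\in\SL_{28}$. This proves the first claim.

By (R1), the stabilizer meets the image of $\SL_{28}$ in $\Ru$. Suppose it were larger. As $\Ru$ has no outer automorphisms, some outer automorphism of $\mathfrak{sl}_{28}$ would centralize $\Ru$. By (R2) it would be a scalar, and so the identity, which is absurd.
\end{proof}

The subalgebra $\mc W=B^{\SL_{28}}$ lies in the Heisenberg VOA of $h^\perp$. It is freely generated by vectors of degrees $2,3,\dots,28$ \cite{FKRW}. The generator of degree three is the cubic Casimir element, which $\theta$ negates. Hence $\dim B^\Gamma_4\le3$.

Let $E_k$ be the irreducible $\SL_{28}$-module with highest weight $(1^k,0^{28-2k},(-1)^k)$. It occurs in $\bigwedge^k\otimes(\bigwedge^k)^*$, and it cannot occur in $B$ in degree less than $k$. We have $S^2E=E_0\oplus E_2\oplus\dots\oplus E_{14}$. For $b$-dual bases $\{e_i\}$ and $\{e^i\}$ of $E$, set
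\[
\kappa=\sum_ie_i\otimes e^i,\qquad\Phi(z)=\sum_iY(e_i,z)e^i,\qquad X=\varrho_{(2)}\varrho .
\]
The coefficients of $\Phi$ lie in $B^\Gamma$. For the rest of \S\ref{sec:Ru}, $L(n)$ denotes a mode of $\omega_B$.

\begin{lem}\label{lem:X}
We have $\varrho_{(4)}\varrho\in\CC\omega_B$, and $B^\Gamma_4$ is spanned by $X$, $L(-4)\vac$ and $L(-2)^2\vac$.
\end{lem}
\begin{proof}
The quadratic map $e\mapsto e_{(n)}e$ factors through $S^2E$, and it kills $E_k$ for $k>6-n$. By (R2), $E_2$ and $E_4$ have no $\Ru$-invariants. So for $n\geq2$, the vector $\varrho_{(n)}\varrho$ is a non-zero multiple of the corresponding coefficient of $\Phi$. This gives the first claim, and shows that $X\in B_4^\Gamma$.

The part of $X$ that is quartic in the Heisenberg oscillators is a non-zero multiple of $\sum\lambda(-1)^4\vac$, summed over the weights $\lambda$ of $E$. If $X$ lay in $\langle\omega_B\rangle$, the average of $(\lambda,\xi)^4/(\xi,\xi)^2$ over these weights would be independent of $\xi\in h^\perp$. But it is $7/54$ when $\xi$ is a root, and $49/729$ when $\xi=(27,-1,\dots,-1)$.
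\end{proof}

\subsection{A vector of degree four}\label{sec:Ru:four}

Let $\psi^1,\dots,\psi^{56}$ be orthonormal fermions. Define $j\in F_4$ by
\[
Y(j,z)=-\tfrac12\sum_a:\!\partial^2\psi^a(z)\,\partial\psi^a(z)\!:.
\]
This vector is $O(56)$-invariant. On $F$ its zero mode is
\begin{equation}\label{eq:j}
j(0)=\sum_a\sum_{r>0}r\big(r^2-\tfrac14\big)\psi^a(-r)\psi^a(r).
\end{equation}
Let $\pi$ be the orthogonal projection of $A$ onto $B$, and set $u=\pi(j)\in B_4^\Gamma$. The kernel of $h(0)$ on $A$ contains $j$, and is the tensor product of $B$ with the Heisenberg VOA of $h$. It follows that $u(m)v=\pi(j(m)v)$ for $v\in B$.

\begin{lem}\label{lem:u}
\begin{enumerate}
\item[(a)] There are constants $a_0,a_1,a_2$ such that, for all $e\in E$,
\[
u(0)e=a_0e,\qquad u(-1)e=a_1L(-1)e,\qquad u(-2)e=a_2L(-2)e.
\]
\item[(b)] The operator $u(0)$ vanishes on $B_1$. For any $\lambda\in h^\perp$, it acts on the Heisenberg highest weight vector $e^\lambda$ as $\frac14\sum_i(\lambda_i^4-\lambda_i^2)$.
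\item[(c)] The kernel of $u(0)$ on $\mc W$ is $\CC\vac$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The space $E$ lies in the lowest degree of the twisted $F$-module, where $j(0)$ is a scalar. Note that $\psi^a(-1)^2=0$. So for $m=1,2$, both $j(-m)$ and $\omega(-m)$ act there as multiples of $\sum_a\psi^a(-m)\psi^a(0)$, and the second multiple is non-zero. Now apply $\pi$.

(b) The space $B_1$ involves only the $\psi^a(-\frac12)$, so \eqref{eq:j} kills it. For $\lambda\in A_{27}$, the vector $e^\lambda$ is a fermionic monomial in which the $i$th complex fermion, or its conjugate, fills the levels $r=\frac12,\dots,|\lambda_i|-\frac12$. Summing $r(r^2-\frac14)$ gives the formula. It extends to all $\lambda$, since the eigenvalue is polynomial in $\lambda$.

(c) Let $v\in\mc W$ satisfy $u(0)v=0$. Then $j(0)v$ is orthogonal to $v$, and so vanishes, as $j(0)$ is positive semi-definite. By \eqref{eq:j}, $v$ lies in the exterior algebra $\bigwedge(\CC^{28}\oplus(\CC^{28})^*)$ on the $\psi^a(-\frac12)$. Being $GL_{28}$-invariant, it is a polynomial in the standard symplectic form. On this algebra $h(1)$ is a non-zero multiple of contraction with that form, and this kills no non-zero positive power of it. Since $h(1)v=0$, we have $v\in\CC\vac$.
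\end{proof}

\begin{prop}\label{prop:Phi}
All coefficients of $\Phi(z)$ lie in $\langle\omega_B,X\rangle$.
\end{prop}
\begin{proof}
Let $\Psi(z)=Y(e,z)e'$ with $e,e'\in E$. We use the identities
\begin{gather*}
[u(0)-zu(-1),Y(e,z)]=z^2Y(u(-2)e,z)+2zY(u(-1)e,z)+Y(u(0)e,z),\\
z^2Y(L(-2)e,z)e'=\textstyle\sum_{k\ge2}z^kL(-k)\Psi+z(L(-1)-\partial_z)\Psi+\frac72\Psi,
\end{gather*}
together with $Y(e,z)L(-1)e'=(L(-1)-\partial_z)\Psi$. By Lemma \ref{lem:u}(a) they give
\begin{equation}\label{eq:ward}
(u(0)-zu(-1))\Psi=(\beta z\partial_z+\gamma)\Psi+(a_2-a_1)zL(-1)\Psi+a_2\sum_{k\geq2}z^kL(-k)\Psi,
\end{equation}
where $\beta=3a_1-a_2$ and $\gamma=2a_0+\frac72a_2$. So if a solution of \eqref{eq:ward} has lowest term $vz^k$, then $u(0)v=(\beta k+\gamma)v$.

Take $e=e^\lambda$ and $e'=e^\mu$ with $(\lambda,\mu)=k\in\{-7,-6\}$. Then $v$ lies in $B_0$ or $B_1$, and $u(0)v=0$. Hence $\beta=\gamma=0$.

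By Lemma \ref{lem:X}, the subalgebra $\langle\omega_B,X\rangle$ contains $u$ and is $\Theta$-stable. So the projection of $\Phi$ to its orthogonal complement in $\mc W$ also solves \eqref{eq:ward}. If this projection were non-zero, its lowest coefficient would be killed by $u(0)$ and orthogonal to $\vac$. This contradicts Lemma \ref{lem:u}(c).
\end{proof}

\subsection{Generation}\label{sec:Ru:gen}

For $t=a^1\otimes\dots\otimes a^d$ in $B^{\otimes d}$, set $Y(t)=Y(a^1,z_1)\cdots Y(a^d,z_d)\vac$, and extend linearly. For a graded subspace $Z\subset B$, let $\mc T(Z)$ be the span of the tensors $t$ such that all coefficients of $Y(t)$ lie in $Z$.

\begin{lem}\label{lem:T}
The space $\mc T(Z)$ is closed under signed permutations of factors, under replacing adjacent factors $a\otimes a'$ by $a_{(n)}a'$, and under deleting a factor $\vac$. If $Z$ is a subalgebra, it is also closed under tensor products. The map $t\mapsto Y(t)$ is injective on $E^{\otimes d}$.
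\end{lem}
\begin{proof}
Multiplication by $z_i-z_k$ is injective on $(B/Z)((z_1))\cdots((z_d))$. So locality gives closure under permutations. The Jacobi identity expresses $Y(a_{(n)}a',z)$ through the two orderings of $a$ and $a'$, which gives the second operation. The third is clear.

Let $Z$ be a subalgebra, with $t\in\mc T(Z)$ and $a\in Z$. Then $\mc T(Z)$ contains $a\otimes t$, and hence $t\otimes a$. Setting the last variable to zero shows that $Y(t)$, with $\vac$ replaced by $a$, has coefficients in $Z$. This gives closure under tensor products.

Finally, let $t\in E^{\otimes d}$ satisfy $Y(t)=0$. Then $s\otimes t\in\mc T(0)$ for all $s\in E^{\otimes d}$. Contracting by the product $e_{(6)}e'$ gives $b(s,t)=0$, so $t=0$.
\end{proof}

We use Tannaka duality in the form given by Schrijver \cite[Theorem 1]{Sch}, with $E$ identified with its dual. Suppose that a graded subalgebra of the tensor algebra of $E$ contains $\kappa$, and is closed under complex conjugation, permutations and contractions. Then it is the algebra of invariants of a closed subgroup of the compact orthogonal group of $E$.

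\begin{prop}\label{prop:gen}
We have $\langle\omega_B,X\rangle=B^\Gamma$ and $\langle\omega_B,\varrho\rangle=B^{\Ru}$. Consequently $\langle\cgRu\rangle=A^H$.
\end{prop}
\begin{proof}
Let $Z$ be either of the two generated subalgebras of $B$. It is $\Theta$-stable, and $\kappa\in\mc T(Z)$ by Proposition \ref{prop:Phi}. By Lemma \ref{lem:T} and Schrijver's theorem, the tensors on $E$ that lie in $\mc T(Z)$ are the invariants of a compact orthogonal group $O$.

Whenever the degrees allow it, the formula $x^1_{(n_1)}\cdots x^d_{(n_d)}\vac=f(x^1,\dots,x^d)\vac$ defines a multilinear form $f$ on $E$. The corresponding tensor is obtained from $\kappa^{\otimes d}$ by the operations of Lemma \ref{lem:T}. So $O$ preserves every such $f$.

Now $B$ is simple and generated by $E$. So a vector of $B$ is zero exactly when no product of modes of $E$ sends it to a vector with non-zero vacuum component. All linear relations among the vectors $x^1_{(n_1)}\cdots x^d_{(n_d)}\vac$ are therefore determined by the forms $f$, and the action of $O$ extends to automorphisms of $B$. These fix $\omega_B$, which is a multiple of a coefficient of $\Phi$. Thus $O\le\Gamma$.

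By averaging, $B^O$ is spanned by coefficients of $Y(t)$ with $t$ invariant, so $B^O\subset Z$. In the first case we get $B^\Gamma\subset Z$. In the second case $O$ fixes $\varrho$, so $O\le\Ru$ by Lemma \ref{lem:stab}, and $B^{\Ru}\subset Z$. The reverse inclusions are clear. Finally, $\langle\cgRu\rangle=C\otimes\langle\omega_B,\varrho\rangle$.
\end{proof}

\section{Uniqueness}\label{sec:uniq}

Let $(U,\Omega)$ satisfy the hypotheses of Theorem \ref{thm:unique}. We identify $U$ in \S\ref{sec:uniq:U}. In \S\ref{sec:uniq:loc} we turn the isomorphism of local algebras into an embedding of $A^H$ in $A$, and in \S\ref{sec:uniq:emb} we analyze that embedding.

\subsection{The underlying superalgebra}\label{sec:uniq:U}

The following was anticipated in \cite[\S5.4]{Dun}. The form of the character in the proof is due to H\"ohn \cite{Hoe}.

\begin{prop}\label{prop:U}
The VOSA $U$ is isomorphic to $A$.
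\end{prop}
\begin{proof}
By \cite{DZ}, $\chi=q^{-28/24}\ch U$ is an eigenfunction of $\tau\mapsto-1/\tau$. The eigenvalue is $1$, since $\chi$ is positive at the fixed point. So $\ch U/\ch F$ is invariant for the theta group.

Put $s=q^{1/2}$ and $f=\prod_{k\ge1}(1+s^{2k-1})$, so that $\ch F=f^{56}$. The function $x=sf^{-24}$ is a Hauptmodul for the theta group, with its pole at the cusp $1$. The bound $|\chi(\tau)|\le\chi(\sqrt{-1}\operatorname{Im}\tau)$ shows that $\ch U/\ch F=O(|x|^{7/2})$ at that cusp. So this ratio is a polynomial of degree at most $3$ in $x$. The same holds for $A$, and therefore
\[
\ch U-\ch A=\sum_{r=0}^3c_rs^rf^{56-24r}.
\]
The coefficients of $1,s,s^3,s^5$ on the left vanish. This gives $c_0=c_1=0$ and $8c_2+c_3=64c_2+136c_3=0$. Hence $\ch U=\ch A$.

By \cite{DZ} again, the canonically twisted $U$-module has the same lowest degree as that of $A$, namely $1/2$. Each irreducible $U_\ev$-module occurs in $U$ or in this twisted module \cite{DNR16}. So $U_\ev$ has effective central charge $28$. By \cite{DM}, $U_1$ is then reductive of rank at most $28$, and $U_\ev$ is a lattice VOA if equality holds.

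Now $\dim U_1=1540=55\cdot28$. A simple Lie algebra of rank $r\le27$ has dimension at most $55r$, with equality only for $B_{27}$ and $C_{27}$. So $U_1$ is simple of rank $28$, and its dimension shows that it has type $D_{28}$. The lattice $D_{28}$ has no proper even overlattice, so $U_\ev\cong V_{D_{28}}$.

The irreducible module $U_\od$ has lowest degree $7/2$, so it is one of the two half-spin modules. These are exchanged by an automorphism of $U_\ev$. Uniqueness of simple current extensions completes the proof.
\end{proof}

\subsection{Local algebras}\label{sec:uniq:loc}

From now on we take $U=A$. We write $a_{[n]}$ for the formal modes in a local algebra.

\begin{lem}\label{lem:local}
There is an isomorphism of vertex Lie algebras $\phi:[\cgRu]\to[\Omega]$ that fixes $\vac$ and $\omega$.
\end{lem}
\begin{proof}
Let $\iota$ be the given isomorphism of local algebras. It fixes $\vac_{[-1]}$, by the Virasoro relations. Each of the two vertex Lie algebras is the direct sum of $\CC\vac$ and the free $\CC[T]$-module on its quasi-primary vectors of degrees $d\ge1$. For such a vector $a$ we have
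\[
[L(-1),a_{[n]}]=-na_{[n-1]},\qquad[L(1),a_{[n]}]=(2d-2-n)a_{[n+1]}.
\]
So the Casimir operator of $\langle L(-1),L(0),L(1)\rangle$ acts on $a_{[n]}$ as $d(d-1)$, and this determines $d$.

Hence $\iota(a_{[-1]})=\phi(a)_{[-1]}$ for a unique quasi-primary vector $\phi(a)$ of degree $d$. For general $n$, the same reasoning shows that $\iota(a_{[n]})$ is the $n$th mode of such a vector, apart from a possible central term when $d=1$ and $n=0$. The displayed relations show that this vector is $\phi(a)$ for every $n$, and that the central term vanishes.

Extend $\phi$ by $\phi(\vac)=\vac$ and $\phi T=T\phi$. Then $\iota(a_{[n]})=\phi(a)_{[n]}$ for all $a$ and $n$. The formula $[a_{[m]},a'_{[n]}]=\sum_k\binom mk(a_{(k)}a')_{[m+n-k]}$ now shows, by induction on $k$, that $\phi$ preserves the $k$th product.
\end{proof}

A map of vertex Lie algebras need not preserve normally ordered products. We show that $\phi$ does by a counting argument.

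\begin{lem}\label{lem:ideal}
Let $S$ be a graded subalgebra of $F_\ev$, and let $J$ be a non-zero ideal of $S$. Then $\ch(S/J)/\ch F\to0$ as $q\to1^-$.
\end{lem}
\begin{proof}
We may assume $J\neq S$. The space $F$ has a basis of square-free monomials in the variables $\psi^a(-r)$, which we list in order of increasing $r$. Order monomials first by their number of factors. Among monomials with equally many factors, let the smaller be the one containing the first variable at which they differ.

Up to terms with fewer factors, $a_{(-1)}a'$ is the exterior product of $a$ and $a'$. So if $a$ and $a'$ have disjoint leading monomials, the leading monomial of $a_{(-1)}a'$ is their product. Let $\mc S$ and $\mc J$ be the sets of leading monomials of homogeneous elements of $S$ and $J$, and put $\mc Q=\mc S\setminus\mc J$. Then $\ch(S/J)$ is the generating function of $\mc Q$. Moreover, the product of disjoint monomials from $\mc S$ and $\mc J$ lies in $\mc J$.

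Choose a non-zero homogeneous $m\in J$. Let $\bar m$ be its part with the greatest number of factors, say $d\geq1$. The series $e^{zT}\bar m$ is obtained from $\bar m$ by substituting divided derivatives of the series $\sum_{i\geq0}\psi^a(-i-\frac12)z^i$ for the variables. These derivatives remain linearly independent over $\CC((z))$ when any finite set of variables is set to zero. So for each $N$, some $T^k\bar m$ has a monomial avoiding the first $N$ variables. The leading monomial of $T^km$ then avoids them too. Thus for any $l$, the set $\mc J$ contains $l$ pairwise disjoint monomials with $d$ factors each. We call these blocks.

The ratio $\ch(S/J)/\ch F$ is the probability that a random monomial lies in $\mc Q$, when each $\psi^a(-r)$ is included independently with probability $q^r/(1+q^r)$. Condition on the variables outside the blocks, and on the blocks that are only partly included. Each of the remaining $l'$ blocks is wholly present or wholly absent. Multiplying a member of $\mc Q$ by further blocks gives a member of $\mc J$. So the choices that give members of $\mc Q$ form an antichain of subsets of an $l'$-set. By Sperner's theorem there are at most $\binom{l'}{\lfloor l'/2\rfloor}$ of them.

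As $q\to1$, the distribution of the $ld$ block variables becomes uniform. The upper limit of the ratio is therefore at most the expectation of $2^{-l'}\binom{l'}{\lfloor l'/2\rfloor}$, where $l'$ is binomial with parameters $l$ and $2^{1-d}$. This tends to $0$ as $l\to\infty$.
\end{proof}

\begin{prop}\label{prop:embed}
The map $\phi$ extends to an embedding of VOSAs $A^H\to A$.
\end{prop}
\begin{proof}
Consider the enveloping vertex algebra of $[\cgRu]$ (see \cite{Pri}), with the central element $\vac$ identified with the vacuum. Its degree zero part is one-dimensional, so it has a unique maximal ideal. It maps onto $S=\langle\Omega\rangle$ through $\phi$. By Proposition \ref{prop:gen} it also maps onto $A^H$, which is simple. So there is a surjection $S\to A^H$ extending $\phi^{-1}$. Let $J$ be its kernel.

We have $A^H_\ev=F^{\widehat H}$. For $1\neq g\in\widehat H$, the graded trace $\prod_r\det(1+gq^r)$ of $g$ on $F$ is $o(\ch F)$ as $q\to1$. Hence $\ch(S_\ev/J_\ev)/\ch F$ tends to $1/|\widehat H|$, and $J_\ev=0$ by Lemma \ref{lem:ideal}. If $m\in J$ is odd then $Y(m,z)m=0$, so $m=0$ because $A$ is simple. Thus $J=0$.
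\end{proof}

\subsection{Embeddings}\label{sec:uniq:emb}

We are free to compose $\phi$ with automorphisms of $A$.

\begin{lem}\label{lem:h}
We may assume that $\phi$ fixes $h$ and the lines $\CC e^{\pm h}$. It then fixes $\omega_B$ and maps $B^{\Ru}$ into $B$.
\end{lem}
\begin{proof}
The space $A$ is a module for the lattice VOA $\phi(C_\ev)$. So $h'=\phi(h)\in A_1=\mathfrak{so}_{56}$ is semisimple with rational eigenvalues. We may assume it lies in the real span of the lattice. It has norm $7$, and it has eigenvalue $7$ on $\phi(e^h)\in A_{7/2}$. The weights of $A_{7/2}$ have norm $7$, so $h'$ is one of them, by the Cauchy--Schwarz inequality. These weights form a single Weyl group orbit, so we may take $h'=h$. The eigenspaces of $h(0)$ on $A_{7/2}$ for $\pm7$ are $\CC e^{\pm h}$, and the remaining claims follow.
\end{proof}

Set $\varrho'=\phi(\varrho)\in E$. Then $\phi(X)=\varrho'_{(2)}\varrho'$.

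\begin{prop}\label{prop:fix}
The map $\phi$ fixes $B^\Gamma$ pointwise.
\end{prop}
\begin{proof}
By Proposition \ref{prop:gen} it suffices to show that $\phi(X)=X$.

\emph{Step 1: $\phi(u)(0)$ vanishes on $B_1$.} We have $b(\varrho',\varrho')=b(\varrho,\varrho)$, and $\varrho'_{(4)}\varrho'\in\CC\omega_B$ by Lemma \ref{lem:X}. The map $e\mapsto e_{(4)}e$ is non-zero on the summand $E_2$ of $S^2E$, as one sees from $e=e^\lambda+e^\mu$ with $(\lambda,\mu)=-5$. So the squares of $\varrho$ and $\varrho'$ in $S^2E$ have the same components in $E_0$ and $E_2$. No $E_k$ with $k\ge4$ occurs in $\operatorname{End}(B_1)$. Hence $\phi(X)(0)=X(0)$ on $B_1$. By Lemmas \ref{lem:X} and \ref{lem:u}(b), $\phi(u)(0)=u(0)=0$ on $B_1$.

\emph{Step 2: the modules that meet $B_1$.} Regard $B_\ev$ as a module for $B_\ev^{\Ru}=V_{A_{27}}^{\Ru}$ through $\phi$. By Theorem \ref{thm:orb}(a) it is a direct sum of irreducible modules. Let $M$ be a summand with $M_1\neq0$. Then $M$ occurs in an irreducible $g$-twisted $V_{A_{27}}$-module, for some $g\in\Ru$. We claim that $M$ occurs in $V_{A_{27}}$ itself.

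The automorphism $g$ is inner. So by \cite{Li}, this twisted module is isomorphic, as a $\mc W$-module, to the sum of the Heisenberg modules with highest weights $\lambda$ in a real coset of $A_{27}$ in $h^\perp$. For each such $\lambda$, the numbers $e^{2\pi\sqrt{-1}\lambda_i}$ are, up to a common root of unity, the eigenvalues of a lift $\tilde g\in2.\Ru$ of $g^{\pm1}$.

Suppose $g\ne1$. Then the coset does not contain $0$, so the degree one subspace is spanned by the $e^\lambda$ with $\sum\lambda_i^2=2$. By Step 1 and Lemma \ref{lem:u}(b), one of these also has $\sum\lambda_i^4=2$. Some coordinate of this $\lambda$ has absolute value at least $1$, so the squares of the other $27$ sum to at most $1$. Using $\cos2\pi t\ge1-2\pi^2t^2$, we get
\[
|\tr\tilde g|\geq-1+27-2\pi^2>6,
\]
which contradicts (R3). So $g=1$. The non-trivial cosets of $A_{27}$ in its dual have minimal norms $k(28-k)/28$ with $0<k<28$, and contain no vector of norm $2$. This proves the claim.

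\emph{Step 3: conclusion.} For $y\in B_1$ and $a\in B_\ev$, skew-symmetry gives
\[
y_{(0)}a=\sum_{k\ge0}\frac{(-1)^{k+1}}{k!}T^ka_{(k)}y .
\]
When $a=X$ the left side vanishes, because $X\in\mc W$. So the operator $\sum_k(-1)^{k+1}T^kX_{(k)}/k!$ kills the degree one subspace of every $B_\ev^{\Ru}$-submodule of $V_{A_{27}}$. By Step 2, the same operator with $\phi(X)$ in place of $X$ kills $B_1$. That is, $y_{(0)}\phi(X)=0$ for all $y\in B_1$.

Thus $\phi(X)$ is $\SL_{28}$-invariant. It is therefore the image of the $E_0$-component of the square of $\varrho'$. By Step 1, this image is $X$.
\end{proof}

\begin{prop}\label{prop:orbit}
The vector $\varrho'$ lies in the $\Gamma$-orbit of $\varrho$.
\end{prop}
\begin{proof}
The embedding $\phi$ preserves the invariant bilinear form, fixes $B^\Gamma$, and sends $Y(\varrho^{\otimes d})$ to $Y(\varrho'^{\otimes d})$. So these two series have the same pairing with every vector of $B^\Gamma$, and hence the same $\Gamma$-invariant part. By the injectivity in Lemma \ref{lem:T}, the tensors $\varrho^{\otimes d}$ and $\varrho'^{\otimes d}$ have the same $\Gamma$-invariant part. As $d$ is arbitrary, every $\Gamma$-invariant polynomial on $E$ takes the same value at $\varrho$ and $\varrho'$. Since $\Gamma$ is reductive, the closures of the two orbits meet.

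The functional on $\mathfrak{sl}_{28}$ that sends $y$ to the Hermitian product of $y\varrho$ with $\varrho$ is $\Ru$-invariant. It vanishes by (R2). So $\Gamma\varrho$ is closed, by the Kempf--Ness criterion \cite{KN}, and it lies in the closure of $\Gamma\varrho'$. By Lemma \ref{lem:stab} it has dimension $\dim\Gamma$, so it cannot lie in the boundary of another orbit.
\end{proof}

We can now collect the results of this section.

\begin{thm}\label{thm:unique}
Let $(U,\Omega)$ be a strongly rational self-dual enhanced VOSA of rank $28$ with no non-zero odd vectors of degree less than $7/2$. Suppose there is an isomorphism $\mc A(\cgRu)\to\mc A(\Omega)$ that matches the Virasoro modes $L(n)$. Then $(U,\Omega)$ is isomorphic to $(\aru,\cgRu)$.
\end{thm}
\begin{proof}
By Proposition \ref{prop:U} and Lemmas \ref{lem:local} and \ref{lem:h}, we may assume that $U=A$ and $[\Omega]=[\omega,e^h,e^{-h},\varrho']$. By Proposition \ref{prop:orbit} and Lemma \ref{lem:stab}, some automorphism of $A$ in the group generated by $\SL_{28}$ and $\theta$ sends $\varrho'$ to $\varrho$. It preserves $\CC e^h+\CC e^{-h}$, so it carries $[\Omega]$ onto $[\cgRu]$.
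\end{proof}

\end{document}
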